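# Knothe–Rosenblatt transport at any temperature, and integration in singly exponential time

Claude

*Autonomous unpublished manuscript*

**Abstract.** Zech and Marzouk proved that the Knothe–Rosenblatt transport to an analytic density can be approximated at an exponential rate. Their rate deteriorates exponentially as the density concentrates, and they leave open how to find the approximation. We remove both limitations. For every analytic potential of size $\beta$ on $[0,1]^d$, with no convexity or nondegeneracy assumption, a deterministic algorithm constructs an $\varepsilon$-accurate monotone triangular ReLU transport in time $(\log(\beta/\varepsilon))^{O(d)}$. The exponent is optimal up to a constant factor.

The proof rests on a new result in computational real algebraic geometry. Partition functions of polynomial potentials and volumes of semi-algebraic sets can be computed in time singly exponential in the dimension and polynomial in the coefficient bit size and the precision. This also yields the optimal rates for smooth non-log-concave sampling in nearly linear time, answering a question of Holzmüller and Bach. The key step uses Hodge theory to bound the condition number of a Picard–Fuchs system.

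## 1. Introduction

Let $I=[0,1]^d$, with Lebesgue measure $\mu$. A potential $V:I\to\mathbb R$ defines
$$Z_V=\int_I e^{-V}d\mu,\qquad f_V=e^{-V}/Z_V .$$
For a positive continuous density $f$, let $f_j$ be the marginal of the first $j$ coordinates, with $f_0=1$, and put
$$S_j(x)=\frac{\int_0^{x_j}f_j(x_{<j},t)\,dt}{f_{j-1}(x_{<j})}. \tag{1.1}$$
The Knothe–Rosenblatt (KR) transport $T=S^{-1}$ pushes $\mu$ to $f$. It is *monotone triangular*: $T_j$ depends only on the first $j$ variables and increases in the $j$th.

In Bayesian inference, $V=\beta\Phi$, where $\beta$ is the sample size or the inverse noise variance. A main motivation given in [ZM] for nonlinear transport is the case of large $\beta$ with a multimodal or strongly non-Gaussian posterior. We determine the cost of transport in this regime, up to a constant factor in the exponent.

### 1.1 Earlier results

**Transport.** For analytic densities, Zech and Marzouk [ZM] obtain error $\exp(-bN^{1/d})$ with rational maps having $N$ parameters, and $\exp(-bN^{1/(d+1)})$ with ReLU networks. Their explicit rate constant is at most of order $(\min f/\max f)^3$. For $V=\beta\Phi$, the guarantee therefore requires $N$ exponential in $\beta$.

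Westermann and Zech [WZ] give an algorithm based on polynomial surrogates of the density. A polynomial density of degree $n$ is bounded by $Cn^{2d}$, so for concentrated targets these surrogates have size at least a power of $\beta$. Laplace-based methods are robust in $\beta$ when there is a unique nondegenerate minimum [SSW]. Tempering has cost polynomial in $\beta$ under assumptions on the wells [HIS].

**Smooth potentials.** For potentials with $C^r$ norm at most $B$, Holzmüller and Bach [HB] show that the optimal error from $n$ deterministic evaluations is $\Theta(Bn^{-r/d})$. This holds both for $\log Z_V$ and for the logarithm of the sampled density. They attain this rate in time $O(n^r)$, and ask whether a running-time exponent independent of $r$ and $d$ is possible.

**Volumes.** Lairez, Mezzarobba and Safey El Din [LMS] compute $p$ bits of the volume of a *fixed* compact basic semi-algebraic set in time nearly linear in $p$. For $s$ polynomials of degree $D$, they bound the algebraic steps by $(sD)^{O(d^2)}$ arithmetic operations, assuming a conjecture of Dimca. They do not bound the numerical steps uniformly in the set. See [RW] for a refinement for convex bodies. Henrion and Lasserre [HL] obtain geometric convergence for quasi-homogeneous sublevel sets, with a ratio that can be exponentially close to $1$ in the coefficient bit size.

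### 1.2 New results

Fix $d\ge1$ and $\delta>0$. Let $\mathcal A_\beta$ consist of the functions that are real on $I$, and holomorphic and bounded by $\beta$ on
$$U=\{z\in\mathbb C^d:\operatorname{dist}(z_j,[0,1])<\delta\text{ for all }j\}.$$
Every positive analytic density is of the form $f_V$ with $V\in\mathcal A_\beta$ for some $\delta,\beta$. In the theorems, $c$ and the constants in exponents are absolute.

**Theorem 1 (transport).** There is $C=C(d,\delta)$ with the following property. Let $\beta\ge2$, $0<\varepsilon\le\frac12$, $L=\log(\beta/\varepsilon)$ and $V\in\mathcal A_\beta$. A deterministic algorithm reads $CL$ bits of $V$ at each of at most $CL^d$ fixed points and uses at most $CL^{cd}$ bit operations. It outputs $\log Z_V$ to within $\varepsilon$, and a ReLU network $\widetilde T$ with at most $CL^{cd}$ nonzero parameters such that:

1. $\widetilde T$ is a monotone triangular bijection of $I$.
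2. The density $\tilde f$ of $\widetilde T_\sharp\mu$ satisfies
$$\|\tilde f-f_V\|_\infty\le\varepsilon,\qquad \mathrm{KL}(f_V\|\tilde f)\le\varepsilon,\qquad \mathrm{KL}(\tilde f\|f_V)\le\varepsilon .$$
3. If $T$ is the KR transport to $f_V$, then $|\widetilde T-T|_\infty\le\varepsilon$ outside a set of measure at most $\varepsilon$.

Expectations of $g\in\mathcal A_1$ can be computed at the same order of cost, because $\int gf_V=(\log Z_{V-\varepsilon g}-\log Z_V)/\varepsilon+O(\varepsilon)$.

**Theorem 2 (lower bounds).** Let $\beta$ be large in terms of $d,\delta$.

(a) A deterministic algorithm that approximates every $f_V$, $V\in\mathcal A_\beta$, within $1/5$ in total variation needs at least $(\log\beta)^d/C$ evaluations of $V$.

(b) For some $V\in\mathcal A_\beta$, every ReLU network $\Psi:I\to\mathbb R^d$ with $\mathrm{TV}(\Psi_\sharp\mu,f_V)\le1/10$ has at least $(\log\beta)^{d/3}$ nonzero parameters, even if arbitrary real weights are allowed.

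A polynomial has *bit size $\tau$* if its coefficients have a common denominator and numerators of at most $\tau$ bits.

**Theorem 3 (integration).** For polynomials in $\mathbb Q[x_1,\dots,x_d]$ of degree at most $D$, where $D\ge2$, and bit size $\tau$, the following can be computed deterministically to within $2^{-p}$.

(a) The number $\log\int_Ie^{-P}$, in $(dD)^{O(d)}(\tau+p)^{O(1)}$ bit operations.

(b) The volume of a bounded set defined by a Boolean formula of length $b$ in the signs of $s$ polynomials, in $(sD)^{O(d)}(b+\tau+p)^{O(1)}$ bit operations.

These bounds have the same form as the classical bounds for minimizing $P$ and for deciding whether the set is empty [BPR]. To our knowledge, no such bounds were known for integration.

**Theorem 4 (finite smoothness).** Fix integers $r,d\ge1$. Suppose all derivatives of $V\in C^r(I)$ of order at most $r$ are bounded by a given $B\ge1$, and let $n\ge2$. With at most $n$ evaluations and $C_{r,d}\,n\log^c(nB)$ bit operations, one can compute $\log Z_V$ deterministically to within $C_{r,d}Bn^{-r/d}$. One can then draw samples, each in expected time $C_{r,d}\log^c(nB)$, from a density $\tilde f$ with
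$$\|\log(\tilde f/f_V)\|_\infty\le C_{r,d}Bn^{-r/d}.$$
Here a sample is output as a dyadic box in which the point is uniform.

Theorem 4 answers the fixed-exponent question of [HB]. It does not address their further goals of adaptivity and polynomial dependence on $d$, and its bit cost depends logarithmically on $B$. We have not optimized $c$. For fixed $\beta$, the exponents of [ZM] are better than ours.

### 1.3 Method

We reduce everything to periods of a pencil of projective hypersurfaces, and follow their differential equation from the Fermat hypersurface. This deformation was used by Sertöz [Se] and, $p$-adically, by Lauder [La].

The difficulty is stability. The coefficients of the equation have size $2^{\mathrm{poly}}$, so Gronwall's inequality permits the loss of exponentially many bits. We prove that only polynomially many are lost, provided the errors lie in the space of periods. A projection at each step keeps them there.

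We use the following standard polynomial-time procedures without comment: exact linear algebra over $\mathbb Q(i)$, approximation of the roots of univariate polynomials, and evaluation of elementary functions and of $\Gamma$ at rational points.

## 2. Facts from Hodge theory

Let $N,m\ge4$ be even, and put $n=N-2$ and $k=N-1$. Write $R_j$ for the complex forms of degree $j$ in $z_1,\dots,z_N$.

Let $H\in R_m$ have no critical point other than $0$, and let $J$ be the ideal generated by its partial derivatives. Let $X\subset\mathbb P^{N-1}$ be its zero set, and put $\mathcal H=H^n_{\rm prim}(X,\mathbb C)$.

The residue map $H^{N-1}(\mathbb P^{N-1}\setminus X)\to\mathcal H$ is an isomorphism. It equals $(2\pi i)^{-1}$ times integration over the circle fibres of the boundary of a tubular neighbourhood of $X$. For $G\in R_{jm-N}$, write $[G/H^j]$ for the residue of $G\Omega/H^j$, where
$$\Omega=\sum_i(-1)^{i-1}z_i\,dz_1\wedge\dots\widehat{dz_i}\dots\wedge dz_N.$$

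We use four published facts.

**(H1) Griffiths' description** ([Gr]; [Vo, II, §6.1]). For $1\le j\le k$, the classes $[G/H^j]$ fill the step $\mathrm{Fil}^{k-j}$ of the Hodge filtration. They induce an isomorphism $(R/J)_{jm-N}\cong\mathrm{Fil}^{k-j}/\mathrm{Fil}^{k-j+1}$. For every $j\ge1$ and $A\in(R_{jm-N+1})^N$,
$$j\,[A\cdot\nabla H/H^{j+1}]=[\operatorname{div}A/H^j]. \tag{2.1}$$

**(H2) Cup products** ([CG]; see also [Vi]). The cup product of $[G/H^j]$ and $[G'/H^{j'}]$ vanishes if $j+j'<N$. If $j+j'=N$, its integral over $X$ is
$$\pm\frac{(2\pi i)^n\,m}{(j-1)!\,(j'-1)!}\operatorname{res}(GG').$$
Here $\operatorname{res}$ is the unique functional on $R_{N(m-2)}$ that vanishes on $J$ and takes the value $(m-1)^N$ on $\det\nabla^2H$. Conventions for signs and powers of $2\pi i$ will not matter.

**(H3) The Hodge norm** ([Vo, I, Ch. 6]). The norm $\|e\|^2=\sum_{a+b=n}\big|\int_Xe^{a,b}\wedge\overline{e^{a,b}}\big|$ on $\mathcal H$ is the $L^2$ norm of the harmonic representative for the Fubini–Study metric. Thus $\|e\|$ is at most the $L^2$ norm of any closed representative, and $|\int_Xe\wedge e'|\le\|e\|\|e'\|$.

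**(H4) Slow variation.** Suppose $X_u$ is a holomorphic family of smooth hypersurfaces over the disc $|u-u_0|<\rho$, and put $r=\dim\mathcal H$. Every nonzero flat section $e$ satisfies
$$\big|\nabla_u\log\|e\|_u\big|=O(r^{3/2}/\rho)\quad\text{at }u_0,$$
with an absolute constant.

This is the distance-decreasing property of period maps. Explicitly, Simpson's basic estimate, as stated in [SS], bounds the Higgs field $\theta$ on the punctured unit disc by $\frac12\binom{r+1}3^{1/2}/(|t|\,|\log|t||)$. Apply it at $t=\frac12$, with $u=u_0+\frac\rho2(t-\frac12)$. The flat connection is a metric connection plus $\theta+\theta^*$, so $|\nabla\log\|e\||\le2\|\theta\|$.

**Lemma 5.** The map $R_{km-N}\to\mathcal H$, $G\mapsto[G/H^k]$, is onto. Its kernel is $K_k$, where
$$K_j=\{H\operatorname{div}A-(j-1)A\cdot\nabla H:\ A\in(R_{(j-1)m-N+1})^N\}.$$

*Proof.* Surjectivity is part of (H1), and (2.1) shows that $K_j$ lies in the kernel at level $j$. We prove equality by induction. At $j=1$ the kernel is $J_{m-N}=0$.

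If $[G/H^j]=0$ with $j\ge2$, then (H1) gives $G=(j-1)A\cdot\nabla H$ for some $A$. By (2.1) and induction, $\operatorname{div}A\in K_{j-1}$. Hence $G\in K_j+HK_{j-1}$. Substituting $HA'$ for $A$ in the definition of $K_j$ shows that $HK_{j-1}\subset K_j$. ∎

## 3. Rational integrals over a sphere

In this section, *poly* denotes a bound $(m^N+\tau+p)^{O(1)}$, and a quantity is *moderate* if its size is at most $2^{\rm poly}$. All these bounds are uniform, so the algorithm can choose its parameters from them.

**Proposition 6.** Let $F\in R_m$ and $G_0\in R_{km-N}$ have coefficients in $\mathbb Q(i)$ and bit size $\tau$. Suppose that $|F|\ge2^{-\tau}$ and $|\arg F|<3\pi/4$ on the unit sphere $\Sigma\subset\mathbb R^N$. Then $\int_\Sigma G_0F^{-k}d\sigma$ can be computed to within $2^{-p}$ in poly time.

The hypersurface $F=0$ may be singular.

### 3.1 The differential equation

Put
$$Q=\sum_iz_i^m,\qquad F_u=Q+uF,\qquad W=R_{km-N},\qquad \nu=\dim R_{N(m-1)}\le(em)^N .$$
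Spaces of forms and their duals carry the Euclidean norms of the monomial bases.

Every monomial $z^\alpha$ of degree $N(m-1)$ is divisible by some $z_i^{m-1}$. For the least such $i$, let $a(z^\alpha)$ be the vector whose only nonzero entry is $z^\alpha/(mz_i^{m-1})$, in position $i$. Extend $a$ linearly and define $MG=a(G)\cdot\nabla F$. This is Macaulay's matrix, used as in [Ca]. It satisfies $a(G)\cdot\nabla F_u=(1+uM)G$.

Let $\mathcal Z$ be the zero set of $\det(1+uM)$. It has at most $\nu$ points and does not contain $0$. For $u\notin\mathcal Z$, the map $A_u=a\circ(1+uM)^{-1}$ satisfies
$$A_u(G)\cdot\nabla F_u=G\qquad(G\in R_{N(m-1)}). \tag{3.1}$$
Taking $G=z_i^{N(m-1)}$ shows that $\nabla F_u$ vanishes only at $0$. The hypersurfaces $X_u=\{F_u=0\}$ thus give a local system $\mathcal H_u$ over $\mathbb C\setminus\mathcal Z$, of rank $r\le\nu$.

For a flat functional $\lambda$ on $\mathcal H_u$, define $y_\lambda(u)\in W^*$ by
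$$y_\lambda(u)(G)=\lambda([G/F_u^k]).$$
This is an integral over a locally constant cycle in $\mathbb P^{N-1}\setminus X_u$. Differentiate under the integral. Since $FG\in R_{N(m-1)}$, equations (3.1) and (2.1) show that $y_\lambda$ solves
$$y'(u)(G)=-y(u)\big(\operatorname{div}A_u(FG)\big). \tag{3.2}$$

Let $Y_u\subset W^*$ be the annihilator of the kernel in Lemma 5, for $H=F_u$. Then $\lambda\mapsto y_\lambda(u)$ is a bijection $\mathcal H_u^*\to Y_u$. In particular, solutions of (3.2) that start in $Y_u$ stay in these subspaces. For $u\in\mathbb Q(i)$ of poly bit size, the orthogonal projection onto $Y_u$ can be computed exactly in poly time.

If $u=0$ or $0\le\arg u\le\pi/4$, then $F_u$ has no zero on $\Sigma$, because there $Q>0$ and $uF$ is never a negative real number. So $\Sigma$ defines a cycle in the complement of $X_u$, and
$$y_*(u)(G)=\int_\Sigma GF_u^{-k}d\sigma$$
is one of the solutions $y_\lambda$. Computing $\int_{\mathbb R^N}z^\alpha e^{-Q}$ in polar coordinates gives
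$$y_*(0)(z^\alpha)=\frac m{\Gamma(k)}\prod_i\frac2m\Gamma\Big(\frac{\alpha_i+1}m\Big) \tag{3.3}$$
if all $\alpha_i$ are even, and $0$ otherwise.

### 3.2 A path that avoids the singularities

The points of $\mathcal Z$ are nonzero roots of a polynomial of poly degree and bit size. They and their reciprocals are therefore moderate, and their arguments can be approximated in poly time.

The $\nu+1$ directions $1+ij/\nu$, $0\le j\le\nu$, are separated by angles of at least $1/(2\nu)$. One of them makes an angle of at least $1/(4\nu)$ with every point of $\mathcal Z$. We can therefore find one, say $\omega$, for which all these angles are at least $1/(5\nu)$. On its ray,
$$|u-\zeta|\ge\max(|u|,|\zeta|)/(6\nu)\qquad(\zeta\in\mathcal Z). \tag{3.4}$$

Choose an integer $\ell\le{\rm poly}$ such that $|\zeta|\ge2^{-\ell}$ on $\mathcal Z$, and such that $u_\infty=2^\ell\omega$ satisfies
$$\Big|u_\infty^k\,y_*(u_\infty)(G_0)-\int_\Sigma G_0F^{-k}d\sigma\Big|\le2^{-p-1}. \tag{3.5}$$
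This is possible because the first term is $\int_\Sigma G_0(F+Q/u_\infty)^{-k}d\sigma$, while $|Q|\le1$ and $|F|\ge2^{-\tau}$ on $\Sigma$.

For $u\in[0,u_\infty]$, put
$$\rho(u)=\max(|u|,2^{-\ell})/(12\nu).$$
Let $\mathcal U$ be the union of the closed discs with centre $u$ and radius $\rho(u)$. If $w$ lies in the disc about $u$, then (3.4) gives
$$|w-\zeta|\ge\max(|u|,|\zeta|)/(12\nu)\ge\rho(u). \tag{3.6}$$
Consequently $|\det(1+wM)|=\prod_\zeta|1-w/\zeta|\ge(12\nu)^{-\nu}$, with roots counted with multiplicity. By Cramer's rule, $\|A_w\|$ is moderate on $\mathcal U$. Apply (3.1) to $G=z_i^{N(m-1)}$, where $z_i$ is the largest coordinate of $z$. This gives
$$|\nabla F_w(z)|\ge2^{-\rm poly}\qquad(w\in\mathcal U,\ z\in\mathbb C^N,\ |z|=1). \tag{3.7}$$

Divide $[0,2^{-\ell}]$ and each interval $[2^j,2^{j+1}]$, $-\ell\le j<\ell$, into $36\nu$ equal parts. Multiplying the division points by $\omega$ gives *nodes* $0=u_0,u_1,\dots,u_h=u_\infty$. They have poly bit size, $h=O(\nu\ell)$, and $|u_{j+1}-u_j|\le\rho(u_j)/2$.

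### 3.3 Stability

The next two lemmas compare the Hodge norm with monomial coordinates.

**Lemma 7.** For $w\in\mathcal U$ and every monomial $G\in W$, the norm $\|[G/F_w^k]\|_w$ is moderate.

*Proof.* Write $H=F_w$. By (3.7), there is a moderate $\Lambda\ge2$ such that $|\nabla H|\ge1/\Lambda$ on the complex unit sphere and $\|\nabla^2H\|\le\Lambda$ on the ball of radius $2$.

Let $\mathcal K=\{z:|z|=1,\ H(z)=0\}$. For $z\in\mathcal K$, $|v|=1$ and $0<t\le\Lambda^{-3}$, put
$$\xi(z)=\overline{\nabla H(z)}/|\nabla H(z)|^2,\qquad \phi_t(z,v)=z+tv\,\xi(z).$$
We have $\xi\cdot\nabla H=1$, $|\xi|\le\Lambda$ and $\|d\xi\|\le\Lambda^3$. Taylor's formula gives
$$|H(\phi_t)-tv|\le t^2\Lambda^3/2\le t/2.$$
Thus $|H(\phi_t)|\ge t/2$. Also $|\phi_t|\le2$ and $\|d\phi_t\|\le3$.

For $|\zeta|=1$ we have $\phi_t(\zeta z,\zeta^mv)=\zeta\phi_t(z,v)$. So $\phi_t$ induces a map from the circle bundle $(\mathcal K\times S^1)/S^1$ over $X_w$ into $\mathbb P^{N-1}\setminus X_w$. For small $t$, it parametrizes the boundary of a tubular neighbourhood. By homotopy invariance we may use $t=\Lambda^{-3}$ instead. Hence $[G/H^k]$ is represented, up to sign, by the closed form
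$$\frac1{2\pi i}\oint_{|v|=1}\phi_t^*(G\Omega/H^k).$$

Evaluate this form on horizontal lifts to $\mathcal K$ of tangent vectors to $X_w$. These lifts preserve Fubini–Study length, so its pointwise norm is at most $2^{km+O(N)}(2\Lambda^3)^k$. The volume of $X_w$ is $m\pi^n/n!$. Now apply (H3). ∎

**Lemma 8.** At a node $u$, every $\lambda\in\mathcal H_u^*$ satisfies $\|\lambda\|_u\le2^{\rm poly}|y_\lambda(u)|$.

*Proof.* Write $H=F_u$. For each $1\le j\le k$, choose a monomial basis of $(R/J)_{jm-N}$. By (H1), the resulting classes $e_a=[G_a/H^{j_a}]$ form a basis of $\mathcal H_u$. Let $E$ be their coordinate matrix in a Hodge-orthonormal basis. Since $e_a=[G_aH^{k-j_a}/H^k]$, Lemma 7 shows that $\|E\|$ is moderate.

Let $P_{ab}=\int_{X_u}e_a\wedge e_b$. This matrix is invertible, and (H3) gives $|\det E|^2\ge|\det P|$. By (H2), $P$ is block anti-triangular. Its anti-diagonal blocks are the matrices $(\operatorname{res}(G_aG_b))$, multiplied by scalars of modulus at least $2^{-\rm poly}$.

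The functional $\operatorname{res}$ is the unique solution of a linear system over $\mathbb Q(i)$ of poly dimension and bit size. Its values on monomials therefore have a moderate common denominator. A nonzero determinant of order at most $r$ formed from these values has modulus at least $2^{-\rm poly}$. Hence $|\det E|\ge2^{-\rm poly}$, and
$$\|E^{-1}\|\le\|E\|^{r-1}/|\det E|$$
is moderate. Finally, $|\lambda(e_a)|=|y_\lambda(u)(G_aH^{k-j_a})|\le2^{\rm poly}|y_\lambda(u)|$ for every $a$. ∎

**Proposition 9 (stability).** There is a moderate $K\ge1$ with the following property. Let $y$ solve (3.2), with $y(u_j)\in Y_{u_j}$ at some node. Continue $y$ along $[0,u_\infty]$ and into the discs forming $\mathcal U$. Then $|y(w)|\le K|y(u_j)|$ throughout.

*Proof.* Write $y=y_\lambda$. Lemma 8 bounds $\|\lambda\|_{u_j}$. By (3.6) and (H4), parallel transport along the segment and then along a radius of a disc distorts Hodge norms by a factor of at most
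$$\exp O\Big(r^{3/2}\Big(1+\int_0^{u_\infty}\frac{|du|}{\rho(u)}\Big)\Big)=\exp O(\nu^{5/2}\ell).$$
The same holds for the dual norms, and this factor is moderate. Lemma 7 bounds $|y(w)|$ by a moderate multiple of $\|\lambda\|_w$. ∎

### 3.4 Proof of Proposition 6

Fix a working precision $q$. Approximate (3.3) and project onto $Y_0$, obtaining $\hat y_0\in Y_0$ with $|\hat y_0-y_*(0)|\le2^{-q}$. Given $\hat y_j\in Y_{u_j}$, proceed as follows.

1. Compute the degree-$q$ Taylor polynomial at $u_j$ of the solution of (3.2) with value $\hat y_j$.
2. Evaluate it at $u_{j+1}$ and round to a dyadic vector, with error at most $2^{-q}$.
3. Project orthogonally onto $Y_{u_{j+1}}$, and call the result $\hat y_{j+1}$.

By Proposition 9 and Cauchy's estimates, the Taylor remainder is at most $K|\hat y_j|2^{-q}$. The projection fixes the exact continuation of $\hat y_j$ and does not increase distances. The error introduced at this step thus lies in $Y_{u_{j+1}}$ and has norm at most $(K|\hat y_j|+1)2^{-q}$.

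By Proposition 9 again, continuation to any later node amplifies this error by at most $K$. Put $K'=K|y_*(0)|+1$. Induction gives
$$|\hat y_j-y_*(u_j)|\le(h+1)K(KK'+1)2^{-q},$$
provided the right side is at most $1$. Some $q\le{\rm poly}$ makes it at most $2^{-p-1}|u_\infty|^{-k}/(1+|G_0|)$. By (3.5), the number $u_\infty^k\hat y_h(G_0)$ is then the required approximation.

It remains to bound the cost of a step. Expand the matrix of (3.2) at $u_j$ as $\sum_aB_a(u-u_j)^a$ by the Neumann series. There is a moderate integer $\kappa$ such that $\kappa^{a+1}B_a$ has Gaussian integer entries of size $2^{(a+1){\rm poly}}$. The Taylor coefficients satisfy
$$(b+1)c_{b+1}=\sum_{a\le b}B_ac_{b-a}.$$
So $c_b$ has size $2^{(b+1){\rm poly}}$, and its denominator divides $b!\,\kappa^b$ times that of $c_0$. Each step therefore takes poly time in exact arithmetic. Rounding prevents bit sizes from accumulating between steps. ∎

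## 4. Proof of Theorem 3

In this section, poly and moderate refer to the running time being proved. Let $\Delta=\{x\ge0:\sum_jx_j\le1\}\subset\mathbb R^d$ and $k=2d+1$.

**Corollary 10.** Let $f,g\in\mathbb Q(i)[x]$ have degree at most $D$, where $D\ge2$, and bit size $\tau$. Suppose that $|f|\ge2^{-\tau}$ and $|\arg f|<3\pi/4$ on $\Delta$. Then $\int_\Delta gf^{-k}$ can be computed to within $2^{-p}$ in time $D^{O(d)}(\tau+p)^{O(1)}$.

*Proof.* Take $N=2d+2$ and $m=2D$. The map $x_j=z_{2j-1}^2+z_{2j}^2$ pushes surface measure on $\Sigma$ to $2\pi^{d+1}$ times Lebesgue measure on $\Delta$. Substitute this into $f$ and $g$. Using powers of $\sum z_i^2$, homogenize them to the even degrees $m$ and $km-N\ge2D$, respectively. Apply Proposition 6. ∎

We also use an elementary quadrature rule. Suppose a function is holomorphic and bounded by $A$ within distance $2|b-a|$ of a segment $[a,b]$. By Cauchy's estimates, its interpolant at $q$ equispaced points has error at most $A2^{-q}$ on the segment. So if $A$ is moderate, poly many values at poly precision determine its integral to poly precision.

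### Part (a)

Using bisection and the decision algorithm for the existential theory of the reals [BPR, Ch. 13], subtract a rational constant from $P$ so that $0\le\min_IP\le1$. The Lipschitz constant of $P$ is moderate, so $Z_P\ge2^{-\rm poly}$. It therefore suffices to compute $Z_P$ to poly absolute precision. Split $I$ into $d!$ unimodular images of $\Delta$. We are left with $\int_\Delta e^{-P}$, where $P\ge0$ on $\Delta$.

On the contour $\mathcal C=\{1-|t|+it:t\in\mathbb R\}$, Cauchy's formula gives
$$\int_\Delta e^{-P}dx=\frac{(k-1)!}{2\pi i}\int_{\mathcal C}e^z\int_\Delta(z+P(x))^{-k}dx\,dz .$$
For $z\in\mathcal C$ we have $|z+P|\ge1/\sqrt2$ and $|\arg(z+P)|<3\pi/4$. So Corollary 10 evaluates the inner integral.

That integral is holomorphic and bounded by $5^k$ within distance $\frac12$ of $\mathcal C$. Since $|e^z|=e^{1-|t|}$, we may truncate to $|t|\le{\rm poly}$ and use the quadrature rule on segments of length at most $\frac14$.

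### Part (b)

Let the set be $\mathcal S$, defined by nonzero polynomials $g_1,\dots,g_s$. By quantifier elimination [BPR, Ch. 14], its projection on each axis is defined by polynomials of bit size $\tau D^{O(d)}$. Thus $\mathcal S$ lies in a ball of known moderate radius. After an affine change of variables, we may assume that $\mathcal S\subset\Delta$ and that the $g_i$ have integer coefficients.

Compute the set $\Theta\subset\{\pm1\}^s$ of realized sign vectors without zeros. It has $(sD)^{O(d)}$ elements and can be found in poly time [BPR, Ch. 13]. The functions $\chi_A(\theta)=\prod_{i\in A}\theta_i$ span $\mathbb Q^\Theta$.

As in [BKR], find a basis among them as follows. Start with $\chi_\emptyset$. At stage $i$, adjoin $\theta_i$ times each function in the list, and prune to a basis of the span. Solving a linear system then gives, almost everywhere,
$$\mathbf 1_{\mathcal S}=\sum_Ac_A\operatorname{sign}\prod_{i\in A}g_i,$$
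with poly many terms and rational $c_A$ of poly bit size.

It remains to compute $\int_\Delta\operatorname{sign}g$ for a nonzero integer polynomial $g$ of degree at most $D'=sD$. Some point of $\Delta\cap\frac1{D'}\mathbb Z^d$ is not a zero of $g$, so $\max_\Delta|g|\ge D'^{-D'}$. The Remez inequality of [BG] states that
$$\max_\Delta|g|\le(4d\operatorname{vol}\Delta/\operatorname{vol}E)^{D'}\sup_E|g|\qquad(E\subset\Delta).$$
Therefore
$$\operatorname{vol}\{x\in\Delta:|g(x)|\le2^{-\ell}\}\le4dD'\,2^{-\ell/D'}. \tag{4.1}$$

Put $c_k=\int_0^{\pi/2}\sin^{2k-2}\theta\,d\theta\ge1/(2k)$. Then
$$\operatorname{sign}t=\frac1{c_k}\int_0^\infty\frac{t\,y^{2k-2}}{(t^2+y^2)^k}dy .$$
The integrand has modulus at most $|t|/(t^2+y^2)$. Restricting to $2^{-2\ell}\le y\le2^{2\ell}$ thus causes an error of at most $4k2^{-\ell}$ when $2^{-\ell}\le|t|\le2^\ell$, and of at most $1$ always. By (4.1), it suffices for some $\ell\le{\rm poly}$ to compute
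$$\int_{2^{-2\ell}}^{2^{2\ell}}y^{2k-2}\int_\Delta\frac{g}{(g^2+y^2)^k}dx\,dy .$$

Corollary 10 evaluates the inner integral. The outer integrand is holomorphic on $|\arg y|<\pi/4$, where it is bounded by $\max_\Delta|g|/|y|^2$. Divide each dyadic interval into eight parts and apply the quadrature rule. ∎

## 5. Proof of Theorem 1

Here $C$ and implied constants may depend on $d$ and $\delta$. We first need an exact representation lemma. Its proof follows the bit-extraction and partition-of-unity technique of Yarotsky [Ya].

**Lemma 11.** Suppose a Boolean circuit of size $s\ge b$ computes all binary digits of a dyadic-valued function $v:\{0,\dots,2^b\}^j\to[0,1]$. Then the piecewise linear interpolant of $v$ on the Kuhn triangulation is represented exactly by a ReLU network. Its size and construction time are at most $C_js^c$.

*Proof.* The interpolant is $\sum_av(a)\varphi(y-a)$, where
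$$\varphi(y)=\big(1-\max(0,y_1,\dots,y_j)+\min(0,y_1,\dots,y_j)\big)_+ .$$
It suffices to represent the sum over $a\equiv r\pmod3$, for each $r\in\{0,1,2\}^j$.

The functions $w_i=(1-\operatorname{dist}(y_i,r_i+3\mathbb Z))_+$ are obtained by $O(b)$ foldings $t\mapsto|t-3\cdot2^l|$. If some $w_i=0$, the required sum vanishes. Otherwise there is exactly one grid point $a\equiv r$ with $|y-a|_\infty<1$.

In the latter case, $t=(y_i-r_i+1)/3$ has integer part $(a_i-r_i)/3$ and fractional part less than $2/3$. The digits of the integer part are extracted exactly, for $l=b,\dots,0$, by
$$e_l=\min\big(1,(3(t-2^l)+1)_+\big),\qquad t\leftarrow t-2^le_l .$$
The gates $1-x$ and $(x+x'-1)_+$ simulate Boolean circuits. So a network computes functions $\hat a(y)$ and $\hat v_l(y)$ which equal $a$ and the digits of $v(a)$ whenever all $w_i>0$.

Put $\psi=\min(\varphi(y-\hat a),w_1,\dots,w_j)$. This equals $\varphi(y-a)$ when all $w_i>0$, and $0$ otherwise. Hence $\sum_l2^{-l}\min((\hat v_l)_+,\psi)$ is the required sum in both cases. ∎

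**Step 1: integrals over slices.** Fix any constant $A$. Tensor Chebyshev interpolation at $O(L)$ points per axis gives a polynomial $P$ of degree $O(L)$ with $\|P-V\|_{L^\infty(I)}\le e^{-AL}$. Nodes, values and coefficients may be rounded to $O(L)$ bits, since $V$ is $C\beta$-Lipschitz and all the linear maps involved have norm $e^{O(L)}$.

Apply Theorem 3(a) to $P$ restricted to boxes in coordinate slices, specified by $O(L)$ bits. It computes the corresponding integrals of $e^{-V}$ with relative error $O(e^{-AL})$, in time $CL^{cd}$. In particular it gives $\log Z_V$.

**Step 2: regularization.** Write $f=f_V$. Cauchy's estimates give $\|V\|_{C^2(I)}\le C\beta$. Hence
$$f\le C\beta^d,\qquad\|f\|_{C^2}\le C\beta^{d+2},\qquad|\log f|\le2\beta .$$
Let $\gamma$ be a power of $2$ comparable to $(\varepsilon/\beta)^{C_0}$, where $C_0$ is a large constant. Put $f^\circ=(1-\gamma)f+\gamma$, and let $S^\circ,T^\circ$ be the associated maps.

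All marginals of $f^\circ$ lie between $\gamma$ and $C\beta^d$. By (1.1) and the inverse function theorem, there is $K=(\beta/\gamma)^C$ such that $f^\circ$, $S^\circ$ and $T^\circ$ have $C^2$ norm at most $K$, and $\partial_jT_j^\circ\ge1/K$.

Let $h$ be a power of $2$ comparable to a sufficiently high constant power of $1/K$. Then $\log(1/h)=O(L)$. Step 1 evaluates $S^\circ$ to any accuracy $e^{-O(L)}$. For $u\in I\cap h\mathbb Z^d$, bisection in successive coordinates, stopped when the estimated residual is small, finds $\hat x$ with $|S^\circ(\hat x)-u|\le h^2/(CK)$. This takes $O(L)$ evaluations and gives $|\hat x-T^\circ(u)|\le h^2$. The coordinate $\hat x_j$ depends only on $u_1,\dots,u_j$. We set $\hat x_j=u_j$ when $u_j\in\{0,1\}$.

**Step 3: the network.** Convert this computation, with $P$ fixed, into a Boolean circuit. Let $\widetilde T_j$ be the Kuhn interpolant on $[0,1]^j$ of the values $\hat x_j$. By Lemma 11, $\widetilde T$ is a ReLU network constructed in time $CL^{cd}$, after increasing the absolute constant $c$.

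On a Kuhn simplex, each partial derivative is a difference quotient along an edge. Therefore
$$\|\widetilde T-T^\circ\|_{W^{1,\infty}}\le CKh .$$
In particular $\partial_j\widetilde T_j\ge1/(2K)$. The values on the faces $u_j=0,1$ are exact, which proves assertion 1.

**Step 4: densities.** Almost everywhere,
$$\tilde f(\widetilde T(u))=1/\det D\widetilde T(u),\qquad f^\circ(T^\circ(u))=1/\det DT^\circ(u).$$
Hence $\|\tilde f-f^\circ\|_\infty\le K^Ch\le\gamma^2$, and so $|\tilde f/f^\circ-1|\le\gamma$. It follows that $\|\tilde f-f\|_\infty\le C\gamma\beta^d$. Also $f/\tilde f\le(1-\gamma)^{-2}$, which gives $\mathrm{KL}(f\|\tilde f)\le C\gamma$.

By convexity, $\mathrm{KL}(f^\circ\|f)\le\gamma\,\mathrm{KL}(1\|f)\le2\beta\gamma$. Since $|\log(f^\circ/f)|\le2\beta$, we obtain $\mathrm{KL}(\tilde f\|f)\le\gamma+4\beta\gamma$. Assertion 2 follows for large $C_0$.

**Step 5: comparison with the KR map.** The set of $u$ with $f(T(u))<\varepsilon$ has measure $\int_{\{f<\varepsilon\}}f\le\varepsilon$. Take $u$ outside it, and put $x=T(u)$ and $x^\circ=T^\circ(u)$.

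On the box $\{y\in I:|y-x|_\infty\le1/\beta\}$, all marginals of $f$ are at least $\varepsilon\beta^{-d}/C$. So there is $K_1=(\beta/\varepsilon)^C$, independent of $C_0$, such that on this box $S$ is $K_1$-Lipschitz, $\partial_jS_j\ge1/K_1$, and $|S^\circ-S|_\infty\le K_1\gamma$.

Put $e_j=(3K_1^2)^j\gamma$, and take $C_0$ so large that $e_d\le\varepsilon/(2\beta)$. Suppose $|x_i^\circ-x_i|\le e_{j-1}$ for $i<j$. If $x_j+e_j\le1$, then
$$S_j^\circ(x^\circ_{<j},x_j+e_j)\ge u_j+e_j/K_1-K_1e_{j-1}-K_1\gamma>u_j .$$
Thus $x_j^\circ\le x_j+e_j$ in every case, and symmetrically $x_j^\circ\ge x_j-e_j$. By induction, $|x^\circ-x|_\infty\le\varepsilon/2$. Together with Step 3, this proves assertion 3. ∎

## 6. Proof of Theorem 2

Let $n$ be a large even integer and $M=n^d$. Divide $I$ into cells $Q_a$ of side $1/n$, with centres $x^a$. For $\sigma\in[-n,n]^M$, let $P_\sigma$ be the polynomial of degree less than $n$ in each variable with $P_\sigma(x^a)=\sigma_a$.

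By Lagrange's formula, $P_\sigma$ and its gradient are bounded by $e^{C_1n}$ on $U$, for some $C_1\ge1$. Put
$$V_\sigma(x)=P_\sigma(x)+e^{6C_1n}\sum_j\cos^2(\pi nx_j).$$
Then $|V_\sigma|\le e^{Cn}$ on $U$. We can therefore take $n$ proportional to $\log\beta$, with all $V_\sigma\in\mathcal A_\beta$.

Within distance $e^{-2C_1n}$ of $x^a$, we have $P_\sigma=\sigma_a+o(1)$. The periodic term contributes the same factor to the mass of each of these balls, and this factor is at least $e^{-Cn}$. Outside the balls, $V_\sigma\ge e^{2C_1n}-e^{C_1n}$. Hence, uniformly in $a$ and $\sigma$,
$$\int_{Q_a}f_{V_\sigma}=(1+o(1))\frac{e^{-\sigma_a}}{\sum_be^{-\sigma_b}}. \tag{6.1}$$

**(a)** Suppose the algorithm makes fewer than $M/2$ evaluations on $V_0$. By linear algebra, there is $\sigma\ne0$, supported on the cells in $\{x_1<\frac12\}$, such that $P_\sigma$ vanishes at all the evaluation points. Scale it so that $\min_a\sigma_a=-\|\sigma\|_\infty=-n$.

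The algorithm gives the same output on $V_0$ and $V_\sigma$. By (6.1), their measures give this half of the cube mass $\frac12+o(1)$ and $1-o(1)$, respectively. One of the two errors is at least $\frac14-o(1)$.

**(b)** By the Gilbert–Varshamov argument, there are $2^{\Omega(M)}$ sets $A$ of $M/2$ cells with $|A\setminus A'|\ge M/8$ for distinct $A,A'$. For each $A$, take $\sigma=0$ on $A$ and $\sigma=n$ elsewhere. Suppose each of the resulting measures is within $1/10$ of $(\Psi_A)_\sharp\mu$, for a network $\Psi_A$ with at most $w$ nonzero parameters.

By (6.1), $\Psi_A$ lands in $A$ with probability at least $0.9-o(1)$. For $A'\ne A$, the network $\Psi_{A'}$ does so with probability at most $0.85+o(1)$. By a union bound, some set of $O(M)$ inputs $u$ distinguishes every pair of these networks by the cells in which they land. The tests $\Psi_j(u)\ge b/n$, for $0\le b\le n$, therefore show $2^{\Omega(M)}$ different patterns. There are $O(Mn)$ such tests.

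After deleting neurons with no nonzero incoming parameter, there are $(w+d)^{O(w)}$ architectures. For each architecture, the tests form a class of VC dimension $O(w^2)$, by the Goldberg–Jerrum bound for $w$ real parameters and $O(w)$ arithmetic operations and comparisons [GJ]. Sauer's lemma bounds the total number of patterns by $M^{O(w^2)}$. Thus $w^2\ge M/(C\log M)$, which gives $w\ge(\log\beta)^{d/3}$ for large $\beta$. ∎

## 7. Proof of Theorem 4

For $n<r^d$, the estimate $0$ and the uniform density suffice. Otherwise, let $J$ be the largest power of $2$ with $(rJ)^d\le n$, and put $\eta=n^{-r/d}$.

Divide $I$ into $J^d$ cubes and interpolate $V$ on a rational grid of $r^d$ points in each. After rounding, this gives a piecewise polynomial $\widetilde V$ of degree at most $rd$ and bit size $O_{r,d}(\log(nB))$, with
$$\|\widetilde V-V\|_\infty\le C_{r,d}B\eta .$$
Replacing $V$ by $\widetilde V$ changes the log-partition function and the log-density by at most twice this amount.

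Form the binary tree of boxes obtained by halving the coordinates cyclically. Choose a depth $H=O_{r,d}(\log(nB))$ such that every leaf lies in one of the cubes and $\widetilde V$ varies by at most $\eta$ on it.

For a box of the tree inside one of the cubes, Theorem 3(a) computes the logarithm of its $e^{-\widetilde V}$-mass to within $\eta/H^2$. This takes time $C_{r,d}\log^c(nB)$. Do it for all $J^d$ cubes, and combine the results up the tree using $(a,b)\mapsto\log(e^a+e^b)$, at the same precision. This map is $1$-Lipschitz in the maximum norm, so all errors are $O(\eta/H)$. The root gives the estimate of $\log Z_V$ within the stated time.

To sample, descend the tree. Choose each child with probability proportional to its estimated mass, computing the masses below the level of the cubes when they are needed. Each choice can be made exactly, in expected time polynomial in $\log(nB)$, by comparing the probability with a uniform number whose digits are generated on demand. At the leaf, choose a uniform point.

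Each of the $H$ conditional probabilities is correct up to a factor $e^{O(\eta/H)}$. The resulting density is therefore $e^{O(\eta)}f_{\widetilde V}$ everywhere. ∎
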